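# Automating Cut-Free Deep Inference Is NP-Hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We will see that short proofs in KS, the local cut-free system for classical logic, can be found efficiently if and only if P = NP. This remains true when a proof with cuts is supplied with the input. Given a tautology and a proof of it in SKS, it is NP-hard to tell whether it has a cut-free proof of polynomial size or has none even of quasipolynomial size. The lower bound behind this result is unconditional. It is obtained by reading structures as electrical networks whose resistances are almost commuting operators.

**Contents.** 1 Introduction · 2 The Calculus of Structures · 3 Tautologies from Span Programs · 4 Resistance · 5 The Lower Bound · 6 Hardness of Proof Search · 7 Conclusions

## 1 Introduction

A rule that applies anywhere inside a formula offers many ways to continue a proof. Take the switch rule:

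$$\mathsf s\;\frac{K\{A\wedge(B\vee C)\}}{K\{(A\wedge B)\vee C\}}\;.$$

Read upwards, it may push a disjunct into any part of a neighbouring conjunction, at any depth. System KS [BT01, Brü03] has five rules of this kind and no cut. Their freedom pays in proof size: on some tautologies KS is exponentially more concise than the cut-free sequent calculus, resolution and bounded-depth Frege systems [BG09, Das15].

Brünnler ends [Brü03] by asking whether the resulting non-determinism can be restricted, for instance by a notion of uniform proof. Part of it can be removed [Kah14]. Whether the short proofs can be found efficiently is the first question on a recent list of open problems in deep inference [BS25].

Let us call a system *automatable* if some algorithm proves each tautology in time polynomial in the size of its shortest proof [BPR00]. I show that KS is automatable only if P = NP. The reduction (Theorem 6.3) turns a CNF $\varphi$ of size $n$ into a tautology, together with a proof of it that uses cuts. If $\varphi$ is satisfiable, the tautology has a KS proof of polynomial size. Otherwise all its KS proofs have size at least

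$$2^{2^{\Omega((\log n)^{1/3})}} .$$

So, unless P = NP, no search strategy is both efficient and able to keep the short proofs. Nor is there a cut elimination procedure whose running time is polynomial in its input and its smallest possible output.

Less was known before. Proof size is hard to approximate within almost linear factors in many systems [ABMP01], which does not exclude automatability. KS becomes as strong as a Frege system once the disjuncts $a\wedge\bar a$ are added to the conclusion (Lemma 2.3), so it inherits from Frege systems a hardness result under cryptographic assumptions [BPR00]. That argument gives nothing when a proof with cuts is supplied.

NP-hardness was proved for resolution by Atserias and Müller [AM20], and later for cutting planes and several algebraic systems [GKMP20, RGN+21]. Those reductions use formulas stating that $\varphi$ has a short resolution refutation, a method that meets obstacles in stronger systems [AARK25, ARKR26]. For KS I know of no published superpolynomial lower bound at all. One follows from Theorem 6.3, but the reduction needs more: a lower bound that disappears exactly when $\varphi$ is satisfiable.

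The proof rests on two ideas.

1. *Resistance.* Conjunction is read as series connection and disjunction as parallel connection. Medial never increases resistance, even when resistances are matrices [AD69]. Switch does not increase it when they commute. A second norm, in the spirit of the Combes–Thomas estimate [CT73], lets us work with matrices that only almost commute, on structures of any depth.
2. *Span programs.* As in [ABMP01, AR08], I start from the problem of finding a small satisfying set for a monotone formula. A tensor power of its span program gives an inconsistent linear system. A small satisfying set gives a small inconsistent subsystem. If there is none, the system looks consistent to almost commuting matrices.

Section 2 fixes the calculus and collects some derivations. Section 3 defines the tautologies and proves the upper bounds. Section 4 develops the semantics of resistance, Section 5 applies it, and Section 6 completes the reduction.

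## 2 The Calculus of Structures

**Definition 2.1.** *Structures* are built by $\wedge$ and $\vee$ from the units $\mathsf t,\mathsf f$ and from atoms, which come in dual pairs $a,\bar a$. They are taken modulo associativity, commutativity and the equations
$$A\vee\mathsf f=A,\qquad A\wedge\mathsf t=A,\qquad \mathsf t\vee\mathsf t=\mathsf t,\qquad \mathsf f\wedge\mathsf f=\mathsf f .$$
System KS consists of the following rules, written from premise to conclusion and applicable in any context $K\{\ \}$:

$$\mathsf{ai}{\downarrow}:\ \mathsf t\to a\vee\bar a\qquad \mathsf{aw}{\downarrow}:\ \mathsf f\to a\qquad \mathsf{ac}{\downarrow}:\ a\vee a\to a$$

$$\mathsf s:\ A\wedge(B\vee C)\to(A\wedge B)\vee C\qquad \mathsf m:\ (A\wedge B)\vee(C\wedge D)\to(A\vee C)\wedge(B\vee D).$$

They are called identity, weakening, contraction, switch and medial. System SKS adds cut $a\wedge\bar a\to\mathsf f$, co-weakening $a\to\mathsf t$ and co-contraction $a\to a\wedge a$. A *derivation* is a sequence of rule applications, and a *proof* is a derivation from $\mathsf t$. Its *size* is the number of occurrences of atoms and units in all its lines. Here *cut-free proof* always means proof in KS. Logarithms are to base 2.

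**Proposition 2.2** ([Brü03, BG09]).

1. Identity, weakening and contraction on arbitrary structures have derivations of polynomial size in KS.
2. SKS, KS with cut, and Frege systems simulate one another in polynomial time.
3. The *super switches* $A\wedge K\{\mathsf t\}\to K\{A\}$ and $K\{A\}\to K\{\mathsf f\}\vee A$ are derivable with at most as many switches as the depth of the hole.

The next observation is well known, cf. [BG09, Jeř09].

**Lemma 2.3.** If $A$ has a Frege proof of size $S$, then $A\vee\bigvee_a(a\wedge\bar a)$, where $a$ ranges over the variables of $A$, has a KS proof of size $S^{O(1)}$.

*Proof.* Translate the proof into KS with cut, and substitute units for the variables that are not in $A$. Replace each cut by a super switch that moves $a\wedge\bar a$ to the outside. At the end, contract and weaken the extra disjuncts. ∎

**Definition 2.4.** A *copying derivation* uses switch and medial, together with weakening, contraction, co-weakening and co-contraction on arbitrary structures. An atom occurrence has two descendants in the next line if it is co-contracted, none if it is co-weakened, and one otherwise. The *multiplicity* of the derivation is the least $\mu\ge1$ such that every occurrence has at most $\mu$ paths of descendants to the conclusion.

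The multiplicity of a sequential composition is at most the product of the multiplicities. For derivations placed side by side it is their maximum. The following is a form of normalisation by atomic flows [GG08, Das15].

**Lemma 2.5.** Suppose a KS proof of $A$ and a copying derivation of multiplicity $\mu$ from $A$ to $B$ have total size $S$. Then $B$ has a KS proof of size $(\mu S)^{O(1)}$.

*Proof.* Concatenate the two. Replace each occurrence of an atom $a$ that has $\lambda$ paths to the conclusion by the conjunction $a^\lambda$ of $\lambda$ copies of $a$, where $a^0=\mathsf t$. The conclusion does not change. Equations, switches, medials, weakenings and contractions keep their form.

An identity becomes $\mathsf t\to a^\lambda\vee\bar a^{\lambda'}$. This is derivable from $\lambda\lambda'$ identities by switch and contraction, or by weakening if $\lambda\lambda'=0$. In a co-contraction, each exponent in the premise is the sum of the two corresponding exponents in the conclusion. So the step is derivable by medial, by induction on the copied structure. A co-weakened structure now has no atoms and equals $\mathsf t$ or $\mathsf f$, so that step is an equation or a weakening. ∎

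Co-contraction and switch allow us to *multiply out* $(\bigvee_kA_k)\wedge(\bigvee_lB_l)$ into $\bigvee_{k,l}(A_k\wedge B_l)$. Each occurrence gets one path into each term that contains it. Thus repeated multiplying out has multiplicity at most the final number of terms.

We also need a pigeonhole principle. Its derivation uses threshold formulas, as in [AGG01, Das14].

**Lemma 2.6.** Let $h,r\ge2$ be powers of two and let $R=hr$. Let $A_{j,l}$, for $j\le R$ and $l\le h$, be structures of total size $S$. There is a copying derivation
$$\text{from}\quad\bigwedge_{j}\bigvee_{l}A_{j,l}\quad\text{to}\quad\bigvee_l\ \bigvee_{|I|=r}\ \bigwedge_{j\in I}A_{j,l}$$
whose size and multiplicity are at most $\bigl(S\binom Rr\bigr)^{O(1)}2^{O(\log^3R)}$.

*Proof.* For a list of length one put $\mathrm{Th}_0(A)=\mathsf t$ and $\mathrm{Th}_1(A)=A$. For a list with two halves of equal length put
$$\mathrm{Th}_k(\vec A,\vec A')=\bigvee_{k_1+k_2=k}\mathrm{Th}_{k_1}(\vec A)\wedge\mathrm{Th}_{k_2}(\vec A'),$$
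where each index is at most the length of its list. On $R$ atoms this structure has size $R^{O(\log R)}$. By induction on the length, co-weakening, weakening and contraction lead from $\mathrm{Th}_{k+1}$ to $\mathrm{Th}_k$ with multiplicity 1.

Write $\vec A\vee\vec B$ for the componentwise disjunction. We derive
$$\mathrm{Th}_k(\vec A\vee\vec B)\ \to\ \bigvee_{k'+k''=k}\mathrm{Th}_{k'}(\vec A)\wedge\mathrm{Th}_{k''}(\vec B).$$
For length one this is an equation. Otherwise apply the induction hypothesis to both halves in every disjunct, multiply out the two resulting disjunctions, and weaken and contract. Each level of the induction contributes a factor of at most $R$ to the multiplicity. The size is $S^{O(1)}R^{O(\log R)}$.

For even $k$, one of $k',k''$ is at least $k/2$. Co-weakening the other conjunct and lowering the index gives $\mathrm{Th}_{k/2}(\vec A)\vee\mathrm{Th}_{k/2}(\vec B)$.

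The premise of the lemma is $\mathrm{Th}_R$ of the list $(\bigvee_lA_{j,l})_j$. Halving the range of $l$ a total of $\log h$ times leads to $\bigvee_l\mathrm{Th}_r((A_{j,l})_j)$, with multiplicity at most $R^{\log R\log h}$. Multiplying out $\mathrm{Th}_r$ gives exactly one term for each set $I$ of size $r$. ∎

## 3 Tautologies from Span Programs

All vector spaces in this section are finite and over $\mathbb F_2$. Fix such a space $\Gamma$ with $N$ elements, called *indices*. Fix also a subspace with $G$ cosets, called *classes*, where $2\le G\le N/2$. We write $i\sim j$ if $i$ and $j$ are *distinct* indices of the same class.

### 3.1 Span Programs

**Definition 3.1.** A *span program* [KW93] is a linear map $\pi:P\to U$, where $P=\bigoplus_{i\in\Gamma}P_i$, together with a *target* $u$ in its image. The spaces $P_i$ and $U$ come with bases. The *size* of the program is $N+\dim P+\dim U$. For $Z\subseteq\Gamma$ let
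$$\mathcal A(Z)=\{\alpha\in P:\ \pi\alpha=u\text{ and }\alpha_i=0\text{ for all }i\in Z\},\qquad\mathcal A=\mathcal A(\emptyset).$$
The set $Z$ *blocks* if $\mathcal A(Z)$ is empty. Equivalently, some linear form $v$ on $U$ has $v(u)=1$ and vanishes on $\pi P_i$ for all $i\notin Z$. The program is *robust* if no set of fewer than $N/2$ indices blocks.

**Lemma 3.2.** Let $f$ be a monotone formula without constants whose variables are indices. One can compute in polynomial time a span program whose blocking sets are exactly the sets that satisfy $f$.

*Proof.* For the variable $i$, take $P_i=U=\mathbb F_2$, the identity map and $u=1$, with all other summands zero. For a disjunction, take the direct sum of the two programs with target $(u,u')$. For a conjunction, take the direct sum, divide $U\oplus U'$ by $(u,u')$, and use the target $(u,0)$. The linear forms on this quotient are the pairs $(v,v')$ with $v(u)=v'(u')$, so a set blocks if and only if it blocks both programs. ∎

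The following addition will guarantee a short proof with cuts.

**Definition 3.3.** Order $\Gamma$ arbitrarily. To *guard* a program, add to $U$ a basis vector $u'$, and add $u'$ to the target. For each pair $i\sim j$ with $i<j$, add a basis vector $u_{ij}$ to $U$, a basis vector with image $u_{ij}$ to $P_i$, and a basis vector with image $u_{ij}+u'$ to $P_j$.

A set blocks the guarded program if and only if it blocks the old one or its complement contains no pair $i\sim j$. A set of the second kind has at least $N-G\ge N/2$ elements. So guarding keeps all blocking sets and preserves robustness.

### 3.2 A Linear System

Call $1,\dots,6$ *directions*. For a set $J$ of directions, let $C_J$ be the tensor product of six factors, with $P$ in the directions of $J$ and $U$ in the others. Let $C_d=\bigoplus_{|J|=d}C_J$. The map $\partial:C_d\to C_{d-1}$ acts on $C_J$ as the sum, over $s\in J$, of $\pi$ applied in direction $s$. Then $\partial\partial=0$.

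A *$d$-cell* is a set of $d$ pairs $(s,i)$ of a direction and an index, with distinct directions. Since $P=\bigoplus P_i$, the space $C_d$ has one summand for each $d$-cell.

Choose $\alpha_0\in\mathcal A$, put $b=\alpha_0\otimes u^{\otimes5}\in C_1$, and consider the system
$$\partial x=b,\qquad x\in C_2 .$$
It has no solution, because for every $x$
$$\partial(b+\partial x)=u^{\otimes6}.\tag{1}$$
Here we assume $u\neq0$, as is the case in every guarded program. In the tensor bases, the scalar equations fall into *blocks*, one for each 1-cell $(s,i)$. The variables of block $(s,i)$ lie on 2-cells that contain $(s,i)$.

To write equations as structures, let $\mathrm{Par}^1(x)=x$ and $\mathrm{Par}^0(x)=\bar x$. For a longer list, split as evenly as possible, let
$$\mathrm{Par}^\beta(\vec x,\vec x')=\bigvee_{\beta'\in\mathbb F_2}\mathrm{Par}^{\beta'}(\vec x)\wedge\mathrm{Par}^{\beta+\beta'}(\vec x').$$
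For the empty list, $\mathrm{Par}^0=\mathsf t$ and $\mathrm{Par}^1=\mathsf f$. On $m$ variables these structures have $O(m^2)$ atom occurrences, and exactly $m^2$ if $m$ is a power of two.

**Definition 3.4.** For each $c\in\Gamma$ take a separate *copy* $x^c$ of the variables. Let $V^c_{s,i}$ be the disjunction of the following structures in the variables of copy $c$:

- $\mathrm{Par}^{\beta+1}(\vec x)$ for each equation $\sum\vec x=\beta$ of block $(s,i)$;
- $x\wedge\bar x$ for each variable $x$ that occurs in this block.

The *structure of the span program* is
$$F=\bigvee_{s}\ \bigvee_{o\sim o'}\ W_{s,o}\wedge W_{s,o'},\qquad\text{where}\quad W_{s,o}=\bigvee_{c\in\Gamma}V^c_{s,\,o+c}.$$

Thus $F$ collects the violated blocks of all copies, shifting those of copy $c$ by $c$, and says that two of them share a direction and a class. It is computable from the program in polynomial time.

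### 3.3 Short Proofs with Cuts

Frege systems simulate Nullstellensatz refutations of constant degree over $\mathbb F_2$ in polynomial time [BIK+97]. Such a refutation of polynomials $p_j$ is an identity $1=\sum_j q_jp_j$.

**Theorem 3.5.** For a guarded program, an SKS proof of $F$ can be computed in polynomial time.

*Proof.* Take new variables $z_{s,i}$. Let $v_s$ be the linear form on $U$, with polynomial coefficients, that vanishes on the old part of $U$ and has $v_s(u')=1$ and $v_s(u_{ij})=z_{s,j}$. Its value on the target is 1. Its value on the image of a basis vector of $P_i$ is $0$, or $1+z_{s,i}$, or $z_{s,j}$ for some $j\sim i$. In the last case write $z_{s,j}=(1+z_{s,i})z_{s,j}+z_{s,i}z_{s,j}$.

Applying $v_1\otimes\dots\otimes v_6$ to (1), with $x=x^0$, therefore gives a refutation of degree at most 8 of the polynomials
$$z_{s,i}z_{s,j}\quad(i\sim j)\qquad\text{and}\qquad(1+z_{s,i})E,$$
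where $E$ ranges over the coordinates of $b+\partial x^0$ in block $(s,i)$. Translate it into a Frege refutation and substitute $V^0_{s,i}$ for $z_{s,i}$. The polynomials of the second kind vanish by the definition of $V^0_{s,i}$, and those of the first kind vanish if $F$ is false. Both facts have immediate Frege proofs. Now use Proposition 2.2. ∎

### 3.4 Short Proofs without Cuts

**Theorem 3.6.** If a program of size $n$ has a blocking set $T$ with $|T|\le N/(32G^2)$, then $F$ has a KS proof of size $n^{O(1)}2^{O(\log^3G)}$.

*Proof.* Let the form $v$ witness that $T$ blocks. Applying $v^{\otimes6}$ to (1) shows that some equations from the blocks $(s,i)$ with $i\in T$ add up to $0=1$. So there is a Frege proof of polynomial size that one of these equations fails. Lemma 2.3 and weakening give, for every $c$, KS proofs of polynomial size of $\bigvee_s\bigvee_{i\in T}V^c_{s,i}$ and hence of
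$$\bigvee_s\ \bigvee_{o\in T+c}W_{s,o}.\tag{2}$$

We use only a few copies. Let $r$ be the least power of two with $G^r>N$, and let $R=8Gr$. Then
$$G^r\le N^2,\qquad r\le2\log N,\qquad\binom Rr\le(32G)^r\le N^{12}.$$
Choose $c_1,\dots,c_R\in\Gamma$ independently at random. A fixed index lies in $r$ of the sets $T+c_j$ with probability at most $(32G)^r(32G^2)^{-r}<1/N$. So we can fix a choice for which no index does.

Let $l$ range over the $6G$ pairs of a direction $s$ and a class. Let $A_{j,l}$ be the disjunction of the $W_{s,o}$ with $o$ in that class and in $T+c_j$. Add $2G$ further values of $l$ with $A_{j,l}=\mathsf f$. By (2), the structure $\bigwedge_j\bigvee_lA_{j,l}$ has a KS proof of polynomial size. Lemma 2.6 leads from it to a disjunction of terms $A=\bigwedge_{j\in I}A_{j,l}$ with $|I|=r$.

A term with a conjunct $\mathsf f$ becomes $\mathsf f$ by co-weakening. In any other term, copy one conjunct and multiply out, obtaining $\bigvee_o(W_{s,o}\wedge A)$. For each $o$ there is a $j\in I$ with $o\notin T+c_j$. Co-weaken $A$ to $A_{j,l}$ and multiply out again. Every resulting term is a disjunct of $F$, and weakening and contraction give $F$.

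These last steps have polynomial size and multiplicity. Also $\log^3R=O(\log^3G+\log N)$. The theorem now follows from Lemma 2.5. ∎

## 4 Resistance

### 4.1 Structures as Networks

Let $H$ be a finite-dimensional real vector space with two inner products, $\langle\cdot,\cdot\rangle$ and $\langle\cdot,\cdot\rangle_*$. Symmetry, transposition and the order of operators refer to the first one. Write $[X,Y]=XY-YX$ and
$$|Y|=\max_{v\ne0}\frac{\|Yv\|}{\|v\|_*},\qquad\text{so that}\quad|XYX'|\le\|X\|\,|Y|\,\|X'\|_*.$$

**Definition 4.1.** An operator $X$ is *$M$-tame* if, in each of the two inner products and for all $v$,
$$M\langle v,Xv\rangle\ \ge\ \max\bigl(\|v\|^2,\ \|Xv\|^2\bigr).$$

**Lemma 4.2.** An $M$-tame operator has norm at most $M$ in both norms, and it has an $M$-tame inverse. The sum of an $M$-tame and an $M'$-tame operator is $(M+M')$-tame.

*Proof.* The norm bound follows from Cauchy–Schwarz. The operator is injective, and substituting $X^{-1}v$ for $v$ shows that its inverse is $M$-tame. For the sum, use $\|Xv\|^2/M+\|X'v\|^2/M'\ge\|Xv+X'v\|^2/(M+M')$. ∎

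**Definition 4.3.** An *$(M,\theta,\varepsilon)$-model* consists of such a space $H$, a vector $\omega$ with $\|\omega\|=\|\omega\|_*=1$, and a symmetric $M$-tame operator $X_a$ for each atom $a$, such that for all atoms $a,a'$
$$(X_a^{-1}+X_{\bar a}^{-1})^{-1}\le\theta\qquad\text{and}\qquad|[X_a,X_{a'}]|\le\varepsilon .$$

**Definition 4.4.** The *energy* $Q_A:H\to[0,\infty]$ of a structure is given by $Q_a(v)=\langle v,X_av\rangle$ and
$$Q_{A\wedge B}(v)=Q_A(v)+Q_B(v),\qquad Q_{A\vee B}(v)=\inf_{v'+v''=v}\bigl(Q_A(v')+Q_B(v'')\bigr).$$
For the units, $Q_{\mathsf t}=0$, while $Q_{\mathsf f}(v)=\infty$ for $v\ne0$ and $Q_{\mathsf f}(0)=0$.

Energy is invariant under the equations of Definition 2.1, and also under $A\vee\mathsf t=\mathsf t$ and $A\wedge\mathsf f=\mathsf f$. With these laws every structure *reduces* to a unit or to a unit-free structure. For unit-free $A$ we have $Q_A(v)=\langle v,X_Av\rangle$, where the *resistance* $X_A$ is given by
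$$X_{A\wedge B}=X_A+X_B,\qquad X_{A\vee B}=(X_A^{-1}+X_B^{-1})^{-1}.$$
Indeed, the infimum is attained where $X_Av'=X_Bv''$.

In the rest of this section structures have at most $S\ge2$ atom occurrences, and $\Lambda=MS$. By Lemma 4.2, every $X_A$ is $\Lambda$-tame.

Write a unit-free structure $A$ as a binary tree. We define the *current* $I_B$ at each node $B$, starting with $I_A=1$. Both children of a conjunction inherit its current. The children of $B\vee C$ get
$$I_B=X_B^{-1}X_{B\vee C}I_{B\vee C},\qquad I_C=X_C^{-1}X_{B\vee C}I_{B\vee C}.$$
The bounds in the next lemma do not depend on the depth of the tree, which is what makes the semantics suitable for deep inference.

**Lemma 4.5.** Let $A=K\{B\}$ and $A'$ be unit-free.

1. $I_B$ has norm at most $\Lambda$ in both norms.
2. $Q_{K\{B'\}}(v)-Q_{K\{B\}}(v)\le Q_{B'}(I_Bv)-Q_B(I_Bv)$ for all $B'$ and $v$.
3. $|[X_A,X_{A'}]|\le\Lambda^6\varepsilon$.

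*Proof.* (1) In either inner product, the number $\langle I_Bv,X_BI_Bv\rangle$ is non-negative, and its value at a node is the sum of its values at the two children. Hence
$$\|I_Bv\|^2\le\Lambda\langle I_Bv,X_BI_Bv\rangle\le\Lambda\langle v,X_Av\rangle\le\Lambda^2\|v\|^2 .$$

(2) At each disjunction above the hole in $K\{B'\}$, use the splitting that is optimal for $K\{B\}$.

(3) We have $[X^{-1},Y]=-X^{-1}[X,Y]X^{-1}$. Induction on $A$ then gives, for every operator $Y$,
$$[X_A,Y]=\sum_aI_a^{\mathsf T}\,[X_a,Y]\,I_a,$$
where the sum is over the leaves. So $|[X_A,Y]|\le\Lambda^3\max_a|[X_a,Y]|$. Apply this once for $A$ and once for $A'$. ∎

### 4.2 Soundness Through Almost Commutation

**Lemma 4.6.** An application of switch, in any context, increases the energy at $\omega$ by at most $\Lambda^{O(1)}\varepsilon$.

*Proof.* Consider $K\{A\wedge(B\vee C)\}\to K\{(A\wedge B)\vee C\}$. If one of $A,B,C$ reduces to a unit, the rewriting has one of the forms
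$$D\to D,\qquad\mathsf f\to D,\qquad D\to\mathsf t,\qquad A\to A\vee C,\qquad A\wedge C\to C,$$
and none of these increases energy. If reducing $K$ erases the hole, the energy does not change. So we may assume that everything is unit-free.

Let $v=I_{A\wedge(B\vee C)}\,\omega$ and $z=X_{B\vee C}\,v$. Both norms of $z$ are at most $\Lambda^2$. Put $Y=X_B^{-1}$ and $Y'=X_C^{-1}$, so that $v=Yz+Y'z$ is the optimal splitting for $B\vee C$. Use the same splitting for $(A\wedge B)\vee C$. By Lemma 4.5(2), the increase is at most
$$Q_A(Yz)-Q_A(Yz+Y'z)\ \le\ -2\langle z,Y'X_AYz\rangle.\tag{3}$$

We compare $Y'X_AY$ with a positive operator. Let $E=1-Y/\Lambda$. Since $Y$ is $\Lambda$-tame, in both inner products
$$\|Ev\|^2\le\|v\|^2-\langle v,Yv\rangle/\Lambda\le(1-\Lambda^{-2})\|v\|^2\qquad\text{for all }v.$$
The binomial series gives $\sqrt Y=\sqrt\Lambda\,\bigl(1-\sum_{j\ge1}\gamma_jE^j\bigr)$, where $\gamma_j>0$ and $\sum\gamma_j=1$. So $\sqrt Y$ is symmetric and has norm at most $2\sqrt\Lambda$ in both norms. For every operator $X$,
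$$|[E^j,X]|\le j(1-\Lambda^{-2})^{(j-1)/2}\,|[E,X]|\le2\Lambda^2|[E,X]|,$$
and therefore $|[\sqrt Y,X]|\le\Lambda^{O(1)}|[X_B,X]|$. The same holds for $Y'$ and $X_C$.

By Lemma 4.5(3), the commutator of any two of $\sqrt Y$, $\sqrt{Y'}$ and $X_A$ is at most $\Lambda^{O(1)}\varepsilon$ in $|\cdot|$. A bounded number of exchanges of adjacent factors now gives
$$\bigl|\,Y'X_AY-\sqrt{Y'}\sqrt Y\,X_A\sqrt Y\sqrt{Y'}\,\bigr|\le\Lambda^{O(1)}\varepsilon .$$
The second operator is positive, so (3) is at most $\Lambda^{O(1)}\varepsilon$. ∎

**Theorem 4.7.** There is an absolute constant $c_0$ such that, if $A$ has a KS proof of size at most $S$, then in every $(M,\theta,\varepsilon)$-model
$$Q_A(\omega)\le\theta S^2+(MS)^{c_0}\varepsilon .$$

*Proof.* We first separate contraction and identity, following the decompositions of [Brü03].

Replace each atom occurrence by a disjunction of copies, one for each of its ancestors that was introduced by an identity or a weakening. Contractions become equations. A disjunction of $\lambda$ copies of $a$ has energy $Q_a/\lambda$, so the new conclusion $A'$ satisfies $Q_{A'}\ge Q_A/S$.

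Next, start from the conjunction of all the structures $a\vee\bar a$ that the proof introduces, with repetitions. Bring each of them to its place by a super switch when it is needed. We obtain a derivation of $A'$ by equations, weakenings, medials and at most $S^2$ switches. Each line has at most $S$ atom occurrences, and the premise has energy at most $\theta S$ at $\omega$.

Weakening does not increase energy. Neither does medial, since a splitting for its premise can be used in both conjuncts of its conclusion. By Lemma 4.6, $Q_{A'}(\omega)\le\theta S+S^2\Lambda^{O(1)}\varepsilon$. ∎

## 5 The Lower Bound

**Theorem 5.1.** There are absolute constants $c_1>0$ and $G_0$ such that, if the program is robust and $G\ge G_0$, then every KS proof of $F$ has size at least $2^{c_1G^{1/6}}$.

Throughout this section the program is robust, and $G$, hence also $N$, is sufficiently large.

The idea is as follows. Pretend that $\partial x=b$ has a solution, and let it drift by the addition of $\partial\zeta$, with $\zeta\in C_3$. At any moment about $\sqrt G$ of the 3-cells are active, and a variable conducts in both polarities only next to an active cell. By the birthday bound, $F$ then usually has high resistance. There is no solution to start from, so we construct only the signs that a solution would contribute on sparse cochains. The second inner product makes the other cochains negligible.

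### 5.1 Signs for Sparse Cochains

The signs play the role of the pseudo-moments in Grigoriev's degree bound [Gri01]; see [DFHT21, HL22] for such bounds from chain complexes. The first lemma adapts the local testing of tensor codes [BS06].

Let $C^d$ be the dual of $C_d$ and let $\delta$ be the transpose of $\partial$. The elements of $C^d$ are *cochains*. The *support* of a cochain is the set of cells on whose summand it is non-zero.

We view the component $k_J$ of a cochain $k$ as a multilinear function of six arguments from $P$, by applying $\pi$ to the arguments outside $J$. Then
$$(\delta k)_J=\sum_{s\in J}k_{J\setminus\{s\}} .$$
A star in a direction outside $J$ stands for any element of $\mathcal A$. The value does not depend on which one is taken.

Put $\eta=10^{-4}$. Call $\nu\in\delta C^2$ *sparse* if its support has at most $\eta N^3$ cells. Let $Z(\nu)$ be the set of indices $i$ such that some pair $(s,i)$ lies in more than $N^2/160$ cells of the support. For sparse $\nu$ we have $|Z(\nu)|\le480\eta N\le N/20$.

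A function on $\mathcal A$ has *generic value* $\beta$ if it equals $\beta$ on $\mathcal A(Z)$ for some $Z$ with $|Z|\le N/10$. By robustness, any four such sets $\mathcal A(Z)$ intersect. So generic values are unique. Moreover, if at most four functions with generic values add up to zero, then so do their generic values.

**Lemma 5.2.** Let $\nu$ be sparse, let $s<s'\le3$, and let $i,j\notin Z(\nu)$. Let $p\in P^3$ satisfy $p_s\in P_i$ and $p_{s'}\in P_j$. Then $\alpha\mapsto\nu_{ss'4}(p,\alpha,*,*)$ has a generic value.

*Proof.* For $r\in\{4,5,6\}$ put $y_r=\nu_{ss'r}(p,\cdot,\cdot,\cdot)$. For distinct $r,r'\in\{4,5,6\}$, join $(r,l)$ to $(r',l')$ if these two pairs, together with $(s,i)$ or with $(s',j)$, form a cell in the support of $\nu$. This graph has at most $N^2/80$ edges. Since $\delta\nu=0$,
$$y_r+y_{r'}=(\nu_{srr'}+\nu_{s'rr'})(p,\cdot,\cdot,\cdot).$$
So if $(r,l)$ and $(r',l')$ are not joined, then $y_r$ and $y_{r'}$ agree whenever their arguments in directions $r$ and $r'$ lie in $P_l$ and $P_{l'}$.

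Let $Z$ be the set of $l$ such that $(4,l)$ or $(5,l)$ has at least $N/4$ neighbours. Then $|Z|\le N/10$. Take $l,l'\notin Z$, $q\in P_l$ and $q'\in P_{l'}$. Fewer than $N/2$ pairs $(6,l'')$ are joined to $(4,l)$ or to $(5,l')$. By robustness, some $\alpha''\in\mathcal A$ vanishes at all these $l''$. Hence
$$y_4(q,q',*)=y_6(q,q',\alpha'')=y_5(q,q',*).$$
The two outer terms are bilinear in $q,q'$. So for all $\alpha,\alpha'\in\mathcal A(Z)$ we get $y_4(\alpha,*,*)=y_5(*,\alpha',*)$, and the left side is independent of $\alpha$. ∎

Denote this generic value by $\kappa^\nu_{ss'}(p)$. It is additive in each argument, and it depends on the argument in the remaining direction only through $\pi$. Extend it multilinearly to all $p_s,p_{s'}$ that vanish on $Z(\nu)$.

Take generic values in $(\delta\nu)_{1234}=0$, first for arguments $p_1,p_2,p_3$ from single summands, and then use multilinearity. We obtain
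$$(\kappa^\nu_{12}+\kappa^\nu_{13}+\kappa^\nu_{23})(p)=\nu_{123}(p,*,*,*)\qquad\text{for }p\in\mathcal A(Z(\nu))^3.\tag{4}$$

Say that $Z_0\subseteq\Gamma$ *covers* a cochain if every cell of its support has an index in $Z_0$. If $Z_0$ covers $e$, it also covers $\delta e$. A cochain is *local* if a set of at most two indices covers it. For local $e\in C^2$, the support of $\delta e$ has at most $120N^2\le\eta N^3/2$ cells.

**Lemma 5.3.** There are signs $\sigma(\nu,e)\in\mathbb F_2$, defined whenever $e\in C^2$ is local and both $\nu$ and $\nu+\delta e$ are sparse, with the following properties.

1. $\sigma(\nu,e)=\sigma(\nu+\delta e,e)$.
2. $\sigma(\nu,e+e')=\sigma(\nu,e)+\sigma(\nu+\delta e,e')$, provided one set of at most two indices covers both $e$ and $e'$, and all terms are defined.
3. $\sigma(0,\delta y)=y(b)$ if $y\in C^1$ is supported on a single cell.

*Proof.* For $|Z|<N/2$ let $\mathcal G(Z)$ be the complete tripartite graph on $\{1,2,3\}\times\mathcal A(Z)$. With its triangles filled in, it is a join of three non-empty sets, and so it is simply connected. Hence a labelling of its edges by $\mathbb F_2$ that sums to zero on every triangle has a *potential*: a function on the vertices whose values at the two ends of an edge add up to the label.

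For $k\in C^2$, let $\hat k$ label the edge between $(s,\alpha)$ and $(s',\alpha')$ by the value of $k_{ss'}$ with $\alpha,\alpha'$ in directions $s,s'$ and stars elsewhere. Define $\hat\kappa^\nu$ on $\mathcal G(Z(\nu))$ in the same way. If $\nu=\delta k$ is sparse, then by (4) the labelling $\hat k+\hat\kappa^\nu$ has a potential $h_k$ on $\mathcal G(Z(\nu))$.

We choose these potentials coherently. If $\delta z=0$, let $g_z$ be the potential of $\hat z$ on $\mathcal G(\emptyset)$ that vanishes at $(1,\alpha_0)$. It is linear in $z$. Choose $h_k$ freely for one $k$ in each relevant coset of $\ker\delta$, and extend so that
$$h_{k+z}=h_k+g_z\qquad\text{whenever }\delta z=0.\tag{5}$$

Now let $\nu=\delta k$, and let a set $Z_0$ of at most two indices cover $e$. Put $Z=Z(\nu)\cup Z(\nu+\delta e)\cup Z_0$ and define
$$\sigma(\nu,e)=h_k(\xi)+h_{k+e}(\xi)\qquad\text{for a vertex }\xi\text{ of }\mathcal G(Z).$$
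On $\mathcal G(Z)$ we have $\hat e=0$. We also have $\hat\kappa^\nu=\hat\kappa^{\nu+\delta e}$ there, because for $i,j\notin Z$ the two functions in Lemma 5.2 agree on $\mathcal A(Z_0)$. So the sum is constant along edges and does not depend on $\xi$. It does not depend on $k$, by (5). It does not depend on $Z_0$, since one vertex serves for two choices.

Property 1 is immediate. For property 2, use a single vertex for all three terms; one exists by robustness.

For property 3, let $\hat y(s,\alpha)$ be the value of $y_s$ with $\alpha$ in direction $s$ and stars elsewhere. This is a potential of $\widehat{\delta y}$, and $\hat y(1,\alpha_0)=y(b)$. So $\sigma(0,\delta y)=g_{\delta y}(\xi)=\hat y(\xi)+y(b)$. If $y$ is supported on $(s,i)$ we may take $Z_0=\{i\}$, and then $\hat y(\xi)=0$. ∎

Where $\sigma(\nu,e)$ is not yet defined, put $\sigma(\nu,e)=0$. Property 1 remains true.

### 5.2 A Model

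Let $L\ge1$ be an integer and put $q=\sqrt G/(25N^3)$. For a 3-cell $w$, let $w+c$ be the cell obtained by adding $c$ to its three indices. Let $D_w$ be the direct sum, over all $c\in\Gamma$, of the summand of $C_3$ at $w+c$. A family $(\zeta_w)_w$ with $\zeta_w\in D_w$ is then the same thing as a family $(\zeta^c)_c$ with $\zeta^c\in C_3$.

Independently for each $w$, choose $\zeta_w$ uniformly and choose an independent *level* $\ell_w\in\{0,\dots,L\}$. Each level below $L$ has probability $q/L$. The cell is *active* if $\ell_w<L$, which happens with probability $q$.

Let $H_w$ be the space of real functions $f(\ell,\zeta)$ on $\{0,\dots,L\}\times D_w$ for which $f(0,\cdot)$ is constant. With $\nabla f(\ell,\zeta)=f(\ell+1,\zeta)-f(\ell,\zeta)$, put
$$\langle f,g\rangle=\mathbb E[fg],\qquad\langle f,g\rangle_*=\mathbb E[fg]+\frac qL\,\mathbb E_\zeta\sum_{\ell<L}\nabla f\,\nabla g .$$
Then $\|f\|^2\le\|f\|_*^2\le5\|f\|^2$.

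**Lemma 5.4.**

1. If $f(0,\cdot)=0$, then $\|f\|_*^2\ge(1+q/L^2)\|f\|^2$.
2. Let $\phi$ be a linear form on $D_w$ and let $\beta\in\mathbb F_2$. Put $\rho(\ell,\zeta)=1$ if $\phi(\zeta)=\beta$, and $\rho(\ell,\zeta)=2^\ell$ otherwise. Multiplication by $\rho$ is a $(10\cdot2^L)$-tame operator on $H_w$.

*Proof.* (1) By Cauchy–Schwarz, $f(\ell,\zeta)^2\le L\sum_{\ell'<L}\nabla f(\ell',\zeta)^2$. Take expectations.

(2) At level 0 we have $\rho=1$, so the multiplication preserves $H_w$. Let $f,f'$ and $\rho,\rho'$ be values at consecutive levels, for the same $\zeta$. Then $\rho\le\rho'\le2\rho$, and
$$(f'-f)(\rho'f'-\rho f)=\tfrac12(\rho+\rho')(f'-f)^2+\tfrac12(\rho'-\rho)(f'^2-f^2)\ \ge\ -\tfrac12\rho f^2 .$$
Summing gives $\langle f,\rho f\rangle_*\ge\frac12\mathbb E[\rho f^2]$. Also $\mathbb E[\rho f^2]\ge\max(\|f\|^2,\,2^{-L}\|\rho f\|^2)$. Together with the comparison of the two norms, this proves the claim for both inner products. ∎

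Give $\bigotimes_wH_w$ the two tensor inner products. Its elements are functions of all the $\ell_w$ and $\zeta_w$. For a family $\nu=(\nu^c)_c$ of cochains in $C^3$, the *sector* $H_\nu$ consists of the functions with
$$f(\ell,\zeta+\zeta')=(-1)^{\sum_c\nu^c(\zeta'^c)}f(\ell,\zeta)\qquad\text{for all }\zeta'.$$
The tensor product is the direct sum of the sectors. They are orthogonal in both inner products, since translations preserve both.

A sector is a tensor product of subspaces of the $H_w$. If $\nu$ is non-zero on $D_w$, then the functions in the factor at $w$ vanish at level 0. So if some $\nu^c$ has at least $m$ cells in its support, Lemma 5.4(1) gives
$$\|f\|_*^2\ge(1+q/L^2)^m\,\|f\|^2\qquad\text{for }f\in H_\nu.\tag{6}$$

Let $H$ be the sum of the sectors with $\nu^c\in\delta C^2$ for all $c$. Let $\omega$ be the constant function 1.

We need two facts about resistances that are positive numbers. Both follow by induction. Take a unit-free structure with $m$ atom occurrences, and a truth assignment.

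- **(T)** If the structure is true and its true atoms have resistance at most $\lambda$, then it has resistance at most $m\lambda$.
- **(F)** If the structure is false and its false atoms have resistance at least $\lambda$, then it has resistance at least $\lambda/m$.

A variable of copy $c$ is a coordinate $e\in C^2$, supported on a single 2-cell. Denote it by $x^c_e$. We have
$$e(\partial\zeta^c)=\sum_w\phi_w(\zeta_w),$$
where the $\phi_w$ are linear forms and $w$ ranges over the $4N$ cells for which $w+c$ contains that 2-cell. Take the structure $\mathrm{Par}^\beta$ on these $4N$ bits. Give its atoms "$\phi_w(\zeta_w)=\beta'$" the resistances of Lemma 5.4(2), and let the function $\rho^\beta_{c,e}$ be its resistance.

By Lemma 4.2, multiplication by $\rho^\beta_{c,e}$ is $M$-tame, where
$$M=160N^22^L.$$
By (T), at every point one of $\rho^0_{c,e}$ and $\rho^1_{c,e}$ is at most $16N^2$.

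Translation by $\zeta'$ exchanges these two functions if $\delta e(\zeta'^c)=1$, and fixes them otherwise. Hence
$$\rho^\beta_{c,e}=\rho^+_{c,e}+(-1)^\beta\rho^-_{c,e},$$
where multiplication by $\rho^+_{c,e}$ preserves each sector, and multiplication by $\rho^-_{c,e}$ adds $\delta e$ to $\nu^c$.

**Definition 5.5.** For the atom $a$ that says $x^c_e=\beta$, define $X_a$ on $H$ by
$$X_af=\rho_{c,e}^{\,\beta+\sigma(\nu^c,e)}\,f\qquad\text{for }f\in H_\nu .$$
For all other atoms let $X_a=1$.

**Lemma 5.6.** This is an $(M,\,16N^2,\,\varepsilon)$-model with $\varepsilon=2M^2\,2^{-\eta\sqrt G/(100L^2)}$.

*Proof.* Fix $x^c_e$. Group each sector with the one obtained by adding $\delta e$ to $\nu^c$. This splits $H$ into invariant subspaces that are orthogonal in both inner products. By Lemma 5.3(1), on each of them the operators of the two atoms are the multiplications by $\rho^0_{c,e}$ and $\rho^1_{c,e}$, in one order or the other. So they are symmetric and $M$-tame, and the bound $\theta=16N^2$ holds.

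Call a sector *low* if every $\nu^c$ has at most $\eta N^3/2$ cells in its support. Operators of different copies commute. For variables $e,e'$ of the same copy $c$, expand the two products on a low sector in terms of $\rho^+$ and $\rho^-$. They can differ only in the sign of $\rho^-_{c,e}\rho^-_{c,e'}$. But Lemma 5.3(2) gives
$$\sigma(\nu^c,e)+\sigma(\nu^c+\delta e,e')=\sigma(\nu^c,e+e')=\sigma(\nu^c,e')+\sigma(\nu^c+\delta e',e).$$
So every commutator vanishes on the low sectors. If $v'$ is the part of $v$ in the other sectors, then (6) gives
$$\|[X_a,X_{a'}]v\|\le2M^2\|v'\|\le2M^2(1+q/L^2)^{-\eta N^3/4}\|v\|_*\le\varepsilon\|v\|_* .$$
The last step uses $1+\lambda\ge2^\lambda$ for $0\le\lambda\le1$. ∎

### 5.3 The Resistance of the Tautology

On a single disjunct of $F$, the signs behave like a genuine solution.

**Lemma 5.7.** Fix $s$ and $o\sim o'$. There are vectors $\chi^c\in C_2$, a sum of sectors $H'\supseteq H_0$, and an operator $\Delta$ on $H'$, with these properties.

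1. $\chi^c$ satisfies the blocks $(s,o+c)$ and $(s,o'+c)$.
2. $\Delta$ acts as $\pm1$ on each sector, and as $1$ on $H_0$.
3. If the atom $x^c_e=\beta$ occurs in $W_{s,o}\wedge W_{s,o'}$, then its operator preserves $H'$ and acts there as $\Delta\,\rho_{c,e}^{\,\beta+e(\chi^c)}\Delta$.

*Proof.* Let $E^c\subseteq C^2$ be the space of cochains covered by $\{o+c,\,o'+c\}$. It contains the coordinates of all variables of the two blocks. Let $H'$ be the sum of the sectors with $\nu^c\in\delta E^c$ for all $c$. All these $\nu^c$ are sparse.

By Lemma 5.3(2), $\sigma(0,z+e)=\sigma(0,z)+\sigma(0,e)$ for $z,e\in E^c$ with $\delta z=0$. In particular $\sigma(0,\cdot)$ is linear on $E^c\cap\ker\delta$. Extend it to a linear form on $C^2$, that is, to a vector $\chi^c\in C_2$. If $y$ is supported on one of the two blocks, then
$$y(\partial\chi^c)=\sigma(0,\delta y)=y(b).$$
This proves property 1.

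For $e\in E^c$ put $d_c(\delta e)=\sigma(0,e)+e(\chi^c)$. By the choice of $\chi^c$, this depends only on $\delta e$, and $d_c(0)=0$. By Lemma 5.3(2),
$$\sigma(\nu^c,e)=d_c(\nu^c)+d_c(\nu^c+\delta e)+e(\chi^c)\qquad\text{for }\nu^c\in\delta E^c,\ e\in E^c .$$
So properties 2 and 3 hold if $\Delta$ acts on $H_\nu$ as $(-1)^{\sum_cd_c(\nu^c)}$. ∎

**Lemma 5.8.** If $F$ has at most $S$ atom occurrences, then $Q_F(\omega)\ge2^L/(64N^2S^2)$.

*Proof.* Call a choice of levels *good* if there are no $s$ and $o\sim o'$ such that both $(s,o)$ and $(s,o')$ lie in active cells. Each pair $(s,o)$ lies in $10N^2$ cells, and no cell contains both $(s,o)$ and $(s,o')$. So the probability of a bad choice is at most
$$\frac{3N^2}G\,(10N^2q)^2=\frac{300}{625}<\frac12 .$$
The indicator function $\psi$ of the good choices therefore satisfies $\langle\omega,\psi\rangle\ge\frac12$. It lies in $H_0$.

Let $A=W_{s,o}\wedge W_{s,o'}$ be a disjunct of $F$, and apply Lemma 5.7. Since $\partial\partial=0$, both conjuncts of $A$ are false under every assignment of the form $x^c=\chi^c+\partial\zeta^c$. So neither reduces to $\mathsf t$. Discard the disjuncts that reduce to $\mathsf f$ and reduce the others. If none is left, then $Q_F(\omega)=\infty$.

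By Lemma 5.7, $\langle\psi,X_A^{-1}\psi\rangle=\mathbb E[\psi/\rho_A]$. Here $\rho_A$ is the numerical resistance of $A$ when the atom $x^c_e=\beta$ has resistance $\rho_{c,e}^{\,\beta+e(\chi^c)}$.

At a good point, one of the two pairs, say $(s,o)$, lies in no active cell. The resistances of the atoms of $W_{s,o}$ depend only on cells that contain $(s,o)$, and these are all at level $L$. By (F), each of these atoms that is false under $x^c=\chi^c+\partial\zeta^c$ has resistance at least $2^L/(16N^2)$. By (F) again, applied to $W_{s,o}$, we get $\rho_A\ge2^L/(16N^2S)$.

At most $S$ disjuncts are left, so $\langle\psi,X_F^{-1}\psi\rangle\le16N^2S^2\,2^{-L}$. The lemma follows by Cauchy–Schwarz:
$$\tfrac14\le\langle\omega,\psi\rangle^2\le\langle\omega,X_F\,\omega\rangle\,\langle\psi,X_F^{-1}\psi\rangle .\qquad∎$$

*Proof of Theorem 5.1.* Let $F$ have a KS proof of size $S$. Then $F$ is valid, and we have seen that it does not reduce to $\mathsf t$, so it contains a variable. By construction it then contains one from every copy, so $N\le S$. Theorem 4.7 and Lemmas 5.6 and 5.8 give, for every $L$,
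$$\frac{2^L}{64S^4}\ \le\ 16S^4+(MS)^{c_0}\cdot2M^2\cdot2^{-\eta\sqrt G/(100L^2)}.$$
Suppose $S\le2^{L/10}$. Then $(MS)^{c_0}\cdot2M^2\le2^{c_2L}$ for an absolute constant $c_2$. Take
$$L=\Bigl\lfloor\bigl(\eta\sqrt G/(100c_2)\bigr)^{1/3}\Bigr\rfloor .$$
The last summand is now at most 1, so $2^{0.6L}/64\le16\cdot2^{0.4L}+1$. This is false for large $G$. Hence $S>2^{L/10}$, and $L=\Omega(G^{1/6})$. ∎

## 6 Hardness of Proof Search

Dinur and Safra show that the least size of a set satisfying a monotone formula is NP-hard to approximate within $2^{(\log n)^{1-o(1)}}$. The following weaker form is enough for us.

**Theorem 6.1** ([DS04]). Given a CNF $\varphi$ of sufficiently large size $n$, one can compute in polynomial time a monotone formula $f$ without constants and an integer $1\le k\le|f|$ with the following properties, where $g=2^{\lfloor\sqrt{\log n}\rfloor}$. If $\varphi$ is satisfiable, some set of at most $k$ variables satisfies $f$. Otherwise every set that satisfies $f$ has at least $gk$ elements.

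A standard sampling argument moves this gap to the place where we need it.

**Lemma 6.2.** From $\varphi$ one can compute in polynomial time a space $\Gamma$ with $N\ge n$ elements and a span program on it, with the following properties. If $\varphi$ is satisfiable, some set of at most $2N/g$ indices blocks. Otherwise the program is robust.

*Proof.* Let $\mathbb F$ be the smallest field of characteristic 2 with at least $\max(n,|f|,gk)$ elements. Identify the variables of $f$ with elements of $\mathbb F$. Fix a set $\Xi\subseteq\mathbb F$ of size $m=\lceil|\mathbb F|/(gk)\rceil$. Let $\Gamma=\mathbb F^2$, and say that the index $(i_1,i_2)$ *samples* the elements $i_1+i_2\xi$ with $\xi\in\Xi$. Replace each variable of $f$ by the conjunction of the indices that sample it, and apply Lemma 3.2.

If $k$ variables satisfy $f$, then the indices that sample one of them form a blocking set. There are at most $km|\mathbb F|\le2N/g$ of these.

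Now let $\varphi$ be unsatisfiable and let $Z$ block. Let $Y$ be the set of variables all of whose sampling indices lie in $Z$. It satisfies $f$, so $|Y|\ge gk$. For a random index the $m$ samples are uniform and pairwise independent. The number of them in $Y$ has mean $\mu\ge1$ and variance at most $\mu$. It is therefore positive with probability at least $\mu^2/(\mu^2+\mu)\ge\frac12$. So $|Z|\ge N/2$. ∎

**Theorem 6.3.** There are a constant $\gamma>0$ and a polynomial-time algorithm that maps each CNF $\varphi$ of sufficiently large size $n$ to a structure $F$ and an SKS proof of $F$, such that:

1. if $\varphi$ is satisfiable, then $F$ has a KS proof of size $n^{O(1)}$;
2. if $\varphi$ is unsatisfiable, then every KS proof of $F$ has size at least $2^{2^{\gamma(\log n)^{1/3}}}$.

*Proof.* Take the program of Lemma 6.2. Choose a subspace of $\Gamma$ with $G=2^{\lfloor(\log n)^{1/3}\rfloor}$ cosets, guard the program, and let $F$ be its structure. Theorem 3.5 supplies the SKS proof.

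For large $n$ we have $2/g\le1/(32G^2)$, and $\log^3G\le\log n$. So the first claim follows from Theorem 3.6. The second follows from Theorem 5.1. ∎

**Corollary 6.4.** The following are equivalent.

1. P = NP.
2. KS is automatable.
3. Some algorithm turns each SKS proof $\Pi$ into a KS proof of the same conclusion, in time polynomial in the size of $\Pi$ and the size of the shortest such KS proof.

An algorithm as in 2 or 3 that runs in quasipolynomial time would put NP in quasipolynomial time.

*Proof.* Proofs can be checked in polynomial time. So if P = NP, a shortest proof can be found by prefix search. Clearly 2 implies 3.

Given an algorithm as in 3, run it on the proof from Theorem 6.3, and stop it after the time it is allowed in the satisfiable case. If $\varphi$ is satisfiable, it returns a KS proof. Otherwise, for large $n$, it has no time to write one down, because the lower bound exceeds every quasipolynomial. This decides satisfiability, for either time bound. ∎

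**Corollary 6.5.** Assume P ≠ NP. Let a class of KS proofs be complete and automatable, with time measured against the shortest proof *in the class*. Then restricting KS to this class increases proof size superpolynomially.

*Proof.* Otherwise the same algorithm would automate KS. ∎

**Remark 6.6.** These results also hold for the other cut-free systems of [Brü03]. System KSg is polynomially equivalent to KS [BG09]. Erasing terms and quantifiers turns a proof in KSq or KSgq into a propositional proof that is no larger.

## 7 Conclusions

We have seen that short proofs in the local system for classical logic are NP-hard to find, and that a proof with cuts does not help to find them. This limits what any notion of uniform or focused proof can achieve. Unless P = NP, a restriction of KS that makes search efficient must give up some of the short proofs.

The lower bound uses the local form of the rules. Since contraction is atomic, all contractions together cost only a polynomial factor in resistance. Medial costs nothing. Switch is the only rule that needs the resistances to commute.

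Two questions remain. The gap in Theorem 6.3 exceeds every quasipolynomial, but it is smaller than the exponential gap known for resolution. It is limited by the size of the derivation in Lemma 2.6 and by the gap in Theorem 6.1.

**Problem 7.1.** Is it NP-hard to distinguish KS proof size $n^{O(1)}$ from $2^{n^{\Omega(1)}}$?

The method also stops at co-contraction. That rule doubles resistance, and it can alternate with contraction, so the proof of Theorem 4.7 breaks down in its presence.

**Problem 7.2.** Is it NP-hard to automate KS with co-contraction, or SKS itself?

For SKS this is the open question of whether Frege systems are NP-hard to automate.
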